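\documentclass[a4paper,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,bm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\newcommand{\rd}{\partial}
\newcommand{\lmb}{\lambda}
\newcommand{\bl}{\bm{\lambda}}
\newcommand{\tl}{\tilde\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\aleq}{\lesssim}
\newcommand{\calT}{\mathcal T}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calR}{\mathcal R}
\newcommand{\calL}{\mathcal L}
\newcommand{\frkm}{\mathfrak m}
\newcommand{\step}[1]{\par\smallskip\textbf{Step #1.}}

\begin{document}
\title[Quantization of blow-up rates]{Quantization of blow-up rates for smooth radial solutions to the self-dual Chern--Simons--Schr\"odinger equation}
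\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all blow-up rates of polynomial type for smooth radial solutions, of arbitrary size, to the self-dual Chern--Simons--Schr\"odinger equation. Suppose that the $\dot H^1$-norm of such a solution has a finite blow-up exponent, or that it is polynomially bounded and comparable to a monotone function. We prove that the phase of the soliton converges and that its scale is asymptotic to a multiple of
\[
\frac{T-t}{|\log(T-t)|}\qquad\text{or}\qquad\frac{(T-t)^k}{|\log(T-t)|^{2k/(2k-1)}},\quad k=2,3,\dots.
\]
Conversely, each of these rates arises from smooth compactly supported data. For rates of polynomial type, this answers a question of Kim, Kwon, and Oh, who found a continuum of rates in the energy class. The first rate corrects a previously stated power of the logarithm. Both results follow from a nonlocal modulation law, which we derive by differentiating the equation covariantly in time.
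\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns singularity formation for the self-dual Chern--Simons--Schr\"odinger equation of Jackiw and Pi \cite{JP}. Kim, Kwon, and Oh \cite{KKO3} showed that its radial finite energy solutions can blow up at a continuum of rates. They asked whether the rates become rigid and discrete for smooth solutions. We show that this is so for all rates of polynomial type. The possible rates form an explicit sequence (Theorem~\ref{thm:class}), and all of them occur (Theorem~\ref{thm:exist}).

\subsection{Radial self-dual Chern--Simons--Schr\"odinger equation}

For a radial scalar field $u(t,r)$ on $\mathbb R^{1+2}$ in Coulomb gauge, the equation is
\begin{equation}\tag{CSS}\label{CSS}
i\rd_tu+\Delta u-\frac{A_\theta^2}{r^2}u-A_tu+|u|^2u=0,
\end{equation}
where $\Delta=\rd_{rr}+\frac1r\rd_r$ and
\[
A_\theta=-\frac12\int_0^r|u|^2r'dr',\qquad A_t=-\int_r^\infty A_\theta|u|^2\frac{dr'}{r'}.
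\]
It is invariant under phase rotations, the $L^2$-scaling, and the pseudoconformal transform. The $L^2$-norm of $u$ is conserved. So is the energy, which by self-duality is a multiple of the squared $L^2$-norm of $\rd_ru-A_\theta u/r$. The nontrivial solutions of zero energy are the static solitons
\[
Q_{\lmb,\gamma}(r)=\frac{e^{i\gamma}}{\lmb}Q\Big(\frac r\lmb\Big),\qquad Q(r)=\frac{\sqrt8}{1+r^2}.
\]
We call a solution \emph{smooth} if its data lie in $H^\infty=\bigcap_sH^s(\mathbb R^2)$. This regularity persists as long as the $H^1$-norm stays bounded.

\subsection{Known results}

Liu and Smith \cite{LS} proved well-posedness in $L^2$ and scattering below the mass of $Q$. Above that mass, blow-up is described by the following result.

\begin{thm}[Soliton resolution \cite{KKO2}]\label{thm:res}
If a radial $H^1$-solution to \eqref{CSS} blows up at a time $T<\infty$, then $u(t)-Q_{\tl(t),\tilde\gamma(t)}$ converges in $L^2$ as $t\to T$, and $\tl(t)\aleq T-t$. Here $\tl,\tilde\gamma$ are the parameters of Lemma~\ref{lem:dec} below.
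\end{thm}

What remains is to find the scale and the phase. For equivariance indices $m\geq1$, Kim \cite{Kim} proved that every $H^3$ finite-time blow-up has the pseudoconformal rate. The radial case is richer, because $Q$ decays slowly. Smooth radial blow-up solutions with scale $(T-t)^{1+o(1)}$ were constructed in \cite{KKO1}. In \cite{KKO3}, finite energy solutions were constructed with scale $(T-t)^p/|\log(T-t)|$ for every $p>1$, some of them with a divergent phase.

Quantized rates for the harmonic map heat flow were predicted in \cite{BHK} and constructed by Rapha\"el and Schweyer \cite{RS}. For recent constructions in Schr\"odinger-type models, see \cite{JXYZ,TK}. The closest classification result is due to Jeong, Kim, Kim, and Kwon \cite{JKKK}. They proved that a smooth single-bubble blow-up for the Calogero--Moser derivative NLS has either a quantized or a superpolynomial rate. Their proof uses the hierarchy of conservation laws of that integrable model. No such hierarchy is known for \eqref{CSS}.

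\subsection{Main results}

Set
\[
\beta_1\coloneqq1,\qquad\beta_k\coloneqq\frac{2k}{2k-1}\quad\text{for }k\geq2.
\]

\begin{thm}[Quantization of blow-up rates]\label{thm:class}
Let $u$ be a smooth radial solution to \eqref{CSS} that blows up at a time $T<\infty$. Assume that one of the following holds as $t\to T$.
\begin{itemize}
\item[(a)] $\|\nabla u(t)\|_{L^2}=(T-t)^{-\kappa+o(1)}$ for some $\kappa\in\mathbb R$.
\item[(b)] $\|\nabla u(t)\|_{L^2}$ is comparable to a nondecreasing function, and is bounded by some negative power of $T-t$.
\end{itemize}
Then there are an integer $k\geq1$, $\ell>0$, $\gamma^*\in\mathbb R$, and $z^*\in L^2$ such that
\begin{equation}\label{eq:main}
u(t)-Q_{\ell\lmb_k(t),\gamma^*}\to z^*\text{ in }L^2,\qquad\lmb_k(t)\coloneqq\frac{(T-t)^k}{|\log(T-t)|^{\beta_k}},
\end{equation}
and $\ell\lmb_k(t)\|\nabla u(t)\|_{L^2}\to\|\nabla Q\|_{L^2}$.
\end{thm}

\begin{thm}[Existence of every quantized rate]\label{thm:exist}
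For each integer $k\geq1$, there are radial data in $C_c^\infty(\mathbb R^2)$ whose solution blows up in finite time and satisfies the conclusion of Theorem~\ref{thm:class} with this $k$. The data can be taken arbitrarily close to $Q$ in any given $H^s$.
\end{thm}

By \cite{KKO2}, a global nonscattering radial solution with Schwartz data is, as $t\to\infty$, the sum of a soliton $Q_{\lmb(t),\gamma(t)}$, a free wave, and a term tending to zero in $L^2$. The pseudoconformal transform gives the following.

\begin{cor}[Infinite-time blow-up]\label{cor:inf}
If such a solution satisfies $\lmb(t)=t^{-p+o(1)}$ for some $p\in\mathbb R$, then $k=p+1$ is a positive integer, $\gamma(t)$ converges, and $t^{k-1}(\log t)^{\beta_k}\lmb(t)$ has a finite positive limit. Every $k\geq1$ occurs.
\end{cor}

\begin{rem}[On the assumptions]
There is no restriction on the size of $u$. Condition (a) involves no monotonicity, and (b) involves no exponent. We do not treat solutions whose gradient is not polynomially bounded, or oscillates so strongly that both conditions fail. We do not know whether such smooth solutions exist.
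\end{rem}

\begin{rem}[Comparison with \cite{KKO3}]
Since $\beta_k\neq1$ for $k\geq2$, none of the rates $(T-t)^p/|\log(T-t)|$ with $p>1$ is attained by a smooth solution. This confirms the expectation in \cite{KKO3} that the solutions built there have limited regularity. The endpoint $p=1$, which that paper left open, is attained by smooth solutions.
\end{rem}

\begin{rem}[The exponent $\beta_1$]\label{rem:beta}
Theorem~\ref{thm:class} is not compatible with the rate $(T-t)|\log(T-t)|^{-2}$ stated for smooth data in \cite{KKO1}. That power of the logarithm is the coefficient $c$ in the law $b_s+b^2+cb^2/|\log b|\approx0$, where $b=-\lmb\lmb'$ and $ds=dt/\lmb^2$. The value used in \cite{KKO1} is $c=2$, whereas we find $c=1$.

Here is a formal check, independent of our proof. In this regime the energy density is proportional to $\lmb'^2r^2/(r^2+\lmb^2)^2$ up to the radius $R\sim\sqrt{T-t}$, and the energy flux at that radius is of lower order. So the time derivative of $\lmb'^2\log(R/\lmb)$ at fixed $R$ vanishes to leading order. This gives $\lmb''\log(R^2/\lmb^2)=\lmb'^2/\lmb$, which is the above law with $c=1$. We expect the construction in \cite{KKO1} to be unaffected apart from this constant. We do not use it.
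\end{rem}

\subsection{Strategy of the proof}

We read off a complex scale $\bl(t)$, with modulus $\lmb$, from the value $u(t,0)$. Our goal is to justify the law
\begin{equation}\label{eq:formal}
\int^{t-\lmb^2}\frac{\bl''(s)}{t-s}\,ds-\frac{\bl'(t)^2}{\bl(t)}\approx\text{a smoother function of }t.
\end{equation}
Related nonlocal laws govern the harmonic map heat flow \cite{BHK,DPW}. The right-hand side is the radiation arriving at the origin. We do not compute it. Instead, we differentiate \eqref{eq:formal} so many times that it becomes negligible.

\smallskip\textbf{1.} Rough bound on the time frequency.

We use the nonlinearly conjugated variables of \cite{KKO1} and take their covariant \emph{time} derivatives. The resulting system is local, and no modified profile is needed. As in \cite{RoSt,MRR}, we combine a high-order energy with a virial functional. This shows that a time derivative costs about $\lmb^{-1}$, far less than the scaling bound $\lmb^{-2}$.

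\smallskip\textbf{2.} The modulation law.

Because of this gain, the solution in $r\ll\lmb^{1/2}$ can be computed from $\bl$ by integrating in $r$. Seen from outside, the second conjugated variable solves the planar free Schr\"odinger equation with a point source of strength proportional to $\bl''$. Duhamel's formula then gives \eqref{eq:formal}.

\smallskip\textbf{3.} Quantization and construction.

The operator in \eqref{eq:formal} has an inverse of size $|\log\lmb|^{-1}$. So $\bl$ is close to a polynomial on each dyadic time interval, and one monomial $(T-t)^k$ must dominate. The next order determines $\beta_k$. For Theorem~\ref{thm:exist}, we send in a wave that drives $\bl$ to a zero of order $k$, and we control the lower Taylor coefficients by a topological argument.

\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} contains preliminaries. The rough bound is proved in Section~\ref{sec:rough}, and the modulation law in Section~\ref{sec:law}. We prove Theorem~\ref{thm:class} in Section~\ref{sec:class}, and Theorem~\ref{thm:exist} and Corollary~\ref{cor:inf} in Section~\ref{sec:exist}.

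\section{Basic preliminaries}\label{sec:prelim}

\subsection{Notation}

Spatial norms, and spatial integrals written without a measure, refer to $rdr$. We write $\langle f,g\rangle=\int f\bar g$ and $\|f\|=\|f\|_{L^2}$. We set $\tau=T-t$, $\tau_0=T-t_0$, and $L=|\log\tau|$. For functions of time, $\|\cdot\|_t$ is the norm of $L^2(t_0,t)$ and $\mathcal M$ is the Hardy--Littlewood maximal operator. We fix a smooth cutoff $0\leq\chi\leq1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{Covariant time derivatives}

Following \cite{KKO1}, introduce
\[
D=\rd_r-\frac{A_\theta}r,\quad A=\rd_r-\frac{1+A_\theta}r,\quad u_1=Du,\quad u_2=Au_1.
\]
The adjoints are $D^*=-\rd_r-(1+A_\theta)/r$ and $A^*=-\rd_r-(2+A_\theta)/r$. Set
\[
g=\bar uu_1,\qquad W=A_t-\tfrac12|u|^2,\qquad\calT=i\rd_t-W.
\]
Since $\rd_rA_\theta=-\frac12r|u|^2$, equation \eqref{CSS} reads $\calT u=D^*u_1$, and
\[
DD^*=A^*A+|u|^2,\qquad AA^*=-\Delta+V,\qquad V\coloneqq\frac{(2+A_\theta)^2}{r^2}+\frac12|u|^2.
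\]
Moreover, $\rd_rW=-\Re g$ and $\rd_tA_\theta=r\Im g$. Therefore
\[
[\calT,D]=[\calT,A]=-g,\qquad[\calT,D^*]=[\calT,A^*]=\bar g,
\]
and in particular $\calT u_1=A^*u_2$. Define
\[
h_a=\calT^au,\qquad f_a=\calT^au_1,\qquad w_a=\calT^au_2,\qquad g_a=\rd_t^ag.
\]
For a smooth solution, $h_a$, $f_ae^{i\theta}$, and $w_ae^{2i\theta}$ lie in $H^\infty(\mathbb R^2)$. This justifies all integrations by parts below. Since
\begin{equation}\label{eq:leib}
i\rd_t(f\bar h)=(\calT f)\bar h-f\,\overline{\calT h},
\end{equation}
$g_a$ is a linear combination of the products $\bar h_bf_c$ with $b+c=a$.

Let $[gf]_a$ denote any universal linear combination of $g_bf_c$ and $\bar g_bf_c$ with $b+c=a$; it is zero if $a<0$. Define $[gh]_a$ and $[gw]_a$ likewise. Applying $\calT$ to such an expression raises its index by one. The commutator identities give
\begin{equation}\label{eq:hier}
\begin{aligned}
Dh_a&=f_a+[gh]_{a-1},&D^*f_a&=h_{a+1}+[gf]_{a-1},\\
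Af_a&=w_a+[gf]_{a-1},&A^*w_a&=f_{a+1}+[gw]_{a-1}.
\end{aligned}
\end{equation}

Write $\psi_{2a}=f_a$ and $\psi_{2a+1}=w_a$. Given a top index $j$, let $\calQ_p$ be the sum of $|g_a||f_b||w_c|$ over $a+b+c=p-2$ with $a,b\leq j$ and $c\leq j-1$. Let $0<\phi\leq1$ be a Lipschitz weight. One integration by parts in the second line of \eqref{eq:hier} gives
\begin{equation}\label{eq:interp}
\|\phi\psi_p\|^2\leq\|\phi\psi_{p-1}\|\|\phi\psi_{p+1}\|+2\|\phi'\psi_{p-1}\|\|\phi\psi_p\|+C\int\calQ_p,\qquad1\leq p\leq2j.
\end{equation}
We will combine this with an elementary fact about nonnegative numbers $x_0,\dots,x_N$. If $x_0\aleq1$ and $\max_{1\leq p\leq N}x_p=1$, then, for sufficiently small $\varepsilon$,
\begin{equation}\label{eq:convex}
x_p^2\leq x_{p-1}x_{p+1}+\varepsilon\quad(1\leq p<N)\qquad\Longrightarrow\qquad x_N\gtrsim1.
\end{equation}

\subsection{Decomposition near modulated soliton}

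The following is the variational part of the proof of Theorem~\ref{thm:res}.

\begin{lem}[{Nonlinear coercivity \cite[Section 4]{KKO2}}]\label{lem:dec}
Let $u\in H^1$ be radial with $\|u\|+\|u_1\|\leq K$. If $\|\rd_ru\|$ is large enough depending on $K$, then $u=Q_{\tl,\tilde\gamma}+e$ with
\[
\|\rd_re\|+\|e/(r\mathfrak l)\|\aleq_K1,\qquad\mathfrak l(r)\coloneqq1+\log_+(\tl/r).
\]
\end{lem}

It follows that $\tl\|\rd_ru\|=\|Q'\|+O(\tl)$ and $|e|\aleq\mathfrak l$, and hence
\begin{equation}\label{eq:static}
|u|\aleq H\mathfrak l,\qquad\Big|A_\theta+\frac{2r^2}{r^2+\tl^2}\Big|\aleq r\mathfrak l,\qquad H\coloneqq1+\frac{\tl}{r^2+\tl^2}.
\end{equation}
Let $\Theta=\exp\int_0^rA_\theta\,dr'/r'$. Then
\begin{equation}\label{eq:ode}
D=\Theta\,\rd_r\,\Theta^{-1},\qquad A=(r\Theta)\,\rd_r\,(r\Theta)^{-1},\qquad A^*=-(r^2\Theta)^{-1}\,\rd_r\,(r^2\Theta).
\end{equation}
The function $A_\theta$ is bounded and nonincreasing, so $A_\theta\leq-1$ for $r\geq2\tl$. Together with \eqref{eq:static}, this gives
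\begin{equation}\label{eq:Theta}
\Theta\sim\frac{\tl^2}{r^2+\tl^2}\quad(r\leq1),\qquad\frac{\Theta(r)}{\Theta(r')}\aleq\frac{r'}r\quad(r\geq r'\geq\tl).
\end{equation}

\subsection{Standing assumptions}

The estimates of Sections~\ref{sec:rough} and \ref{sec:law} serve both main theorems. In these sections, $u$ is a smooth radial solution on an interval $[t_0,t_*]$ with $t_*<T$. We assume that there is a nonincreasing $C^1$ function $\mu$ such that
\begin{equation}\tag{H1}\label{H1}
\|u\|+\|u_1\|\leq K,\qquad\mu\geq\tau^K,\qquad\mu^{\varsigma}\leq\mu\|\rd_ru\|\leq\mu^{-\varsigma}.
\end{equation}
Given $K\geq1$, the parameters are chosen in the following order:
\begin{itemize}
\item an integer $n\geq K+3$, and $J\coloneqq n-2$;
\item a small $\eps>0$, and $\eps_1\coloneqq\eps/10$;
\item integers $M\geq10n/\eps$ and $j\coloneqq M+3$;
\item a small $\varsigma>0$.
\end{itemize}
Finally, $\tau_0+\mu(t_0)$ is assumed sufficiently small. In Sections~\ref{sec:rough} and \ref{sec:law}, constants depend only on these parameters, and $o(1)$ tends to zero with $\mu$. We choose the parameters so that they also work with $n+1$ in place of $n$.

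\section{Rough bound on the time frequency}\label{sec:rough}

Let $\omega_0=\mu^{-1-\eps_1}$, $R_0=\mu^{1/2}$, and $\phi=R_0/(R_0+r)$. Define a global and a local frequency by
\begin{align*}
\omega&=\max\Big\{\omega_0,\ \max_{1\leq p\leq2j}\|\psi_p\|^{2/p}\Big\},\\
\nu&=\max\Big\{\omega_0,\ (\mu\omega^{2j-\eps_1/8})^{1/(2j)},\ \max_{1\leq p\leq2j}\|\phi\psi_p\|^{2/p}\Big\}.
\end{align*}
These definitions imply
\begin{equation}\label{eq:gain}
\omega^{1/2}\leq\nu\leq\omega,\qquad\mu\omega\geq\omega^{\eps_1/2},\qquad\mu\nu\geq\omega^{\eps_1/4}.
\end{equation}
We write $\mathsf L$ for any factor bounded by $\omega^{C\varsigma}$, with $C$ independent of $\varsigma$. Examples are powers of $\log\omega$ and of $\tl/\mu$. Such factors are absorbed by the gains in \eqref{eq:gain}.

\begin{prop}[Rough bound]\label{prop:rough}
We have $\omega(t)\aleq\omega(t_0)+\mu(t)^{-1-2\eps_1}$.
\end{prop}

\subsection{Estimates at a fixed time}

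\begin{lem}[Pointwise bounds]\label{lem:fixed}
Let $(\Sigma,\omega_*)$ be either $((0,\infty),\omega)$ or $((0,R_0),\nu)$. For $a\leq j$ and $b\leq j-1$, we have on $\Sigma$
\begin{gather}
|h_a|\aleq\omega_*^aH\mathfrak l^C,\qquad|h_b|\leq\mathsf L\omega_*^bH,\qquad\|g_a/H\|_{L^2(\Sigma)}\leq\mathsf L\omega_*^a,\label{eq:fix1}\\
r|f_b|\aleq\omega_*^b(1+r\omega_*^{1/2}),\qquad|w_b|\aleq|\log\mu|\,\omega_*^{b+1}.\label{eq:fix2}
\end{gather}
\end{lem}

\begin{proof}
\textbf{Step 1.} Polynomial bounds.

Up to the term $A_\theta/r=O(\|u\|_{L^4}^2)$, the operators in \eqref{eq:hier} are Cauchy--Riemann operators on $\mathbb R^2$, and these control gradients in $L^2$. Go through the list $h_0,f_0,w_0,h_1,\dots,h_j$ in order, using $H^1\subset L^6$ for the cubic terms. This shows that each of these equivariant functions has $H^1$-norm at most $\omega^C$. A second use of \eqref{eq:hier} gives
\begin{equation}\label{eq:poly}
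\|\rd_rh_b\|_{L^4}\leq\omega^C\quad(b\leq j-1),\qquad\|A^*w_b\|_{L^4}\leq\omega^C\quad(b\leq j-2).
\end{equation}
Hence there is $r_*=\omega^{-C}$ such that, on $r\leq r_*$, the oscillation of $h_b$ and the $L^2$-norm of $h_jf_0$ are at most $1$. For $r\geq r_*$ we have $\mathfrak l\leq\mathsf L$. So the last two bounds in \eqref{eq:fix1} follow from the first one for the same and lower indices.

\step2 Proof of \eqref{eq:fix1}.

We argue by induction on $a$. The case $a=0$ is \eqref{eq:static}. Let $\varphi=\Theta\,\varphi_0(r/\tl)$, where $\varphi_0\geq0$ is a bump function in $(1,2)$. Then $\|D\varphi\|\aleq1$ and $\langle\Theta,\varphi\rangle\sim\tl^2$. The formula for $D^*f_{a-1}$ gives
\[
|\langle h_a,\varphi\rangle|\aleq\omega_*^{a-1}+\mathsf L\mu^{-1}\omega_*^{a-2}\aleq\omega_*^{a-1}.
\]
Thus a weighted average of $h_a/\Theta$ over $[\tl,2\tl]$ is $O(\tl^{-2}\omega_*^{a-1})=O(\tl^{-1}\omega_*^a)$. Note that $\tl^{-1}\Theta\aleq H$.

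Now integrate the formula for $Dh_a$ from this interval, using \eqref{eq:ode}, \eqref{eq:Theta}, and Cauchy--Schwarz. The term $f_a$ contributes $O(\mathfrak l\omega_*^a)$. The cubic terms contribute at most $\mathsf L\mu^{-1}\omega_*^{a-1}H\mathfrak l^C$, which is acceptable by \eqref{eq:gain}.

\step3 Proof of \eqref{eq:fix2}.

The fundamental theorem of calculus on $[r/2,r]$ gives, with norms over $\Sigma$,
\[
r|f_b(r)|\aleq\|f_b\|+r\|w_b\|+\|[gf]_{b-1}\|_{L^1}.
\]
The last term is at most $\mathsf L\mu^{-1}\omega_*^{b-1}$. Next, $|w_b(r)|\aleq|\log\mu|\|A^*w_b\|+\|w_b\|$. For $r\leq1$ this follows by integrating \eqref{eq:ode} from the origin, and for $r\geq1$ from the one-dimensional Sobolev inequality. Finally, induction on $b$ gives $\|A^*w_b\|\aleq\omega_*^{b+1}+\mathsf L\mu^{-1}\omega_*^b$.
\end{proof}

Splitting at $r=R_0$, and using $H\mathfrak l^C\leq\mu^{-C\varsigma}$ for $r\geq R_0$, we obtain
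\begin{equation}\label{eq:Q}
\int\calQ_p\leq\mathsf L\mu^{-1}\nu^{p-1}+\mu^{-C\varsigma}\omega^{p-1}.
\end{equation}
For $p\leq2j$ this is $o(\nu^p)$, because $(\omega/\nu)^{2j}\leq\mu^{-1}\omega^{\eps_1/8}$. Apply \eqref{eq:interp} and \eqref{eq:convex} with the weights $1$ and $\phi$. As $|\phi'|\leq\phi/R_0$ and $R_0^{-2}\ll\nu$, we get
\begin{equation}\label{eq:top}
\omega^{2j}\sim\|f_j\|^2+\omega_0^{2j},\qquad\nu^{2j}\sim\|\phi f_j\|^2+\omega_0^{2j}+\mu\omega^{2j-\eps_1/8}.
\end{equation}

\subsection{Energy and virial estimates}

\begin{proof}[Proof of Proposition~\ref{prop:rough}]
Write $f=f_j$ and $w=w_{j-1}$.

\step1 Energy.

By \eqref{eq:hier},
\[
\tfrac12\rd_t\|f\|^2=\Im\langle f_{j+1},f\rangle=\Im\langle w_j,[gf]_{j-1}\rangle+\Im\langle[gw]_{j-1},f\rangle.
\]
By \eqref{eq:leib}, $\langle w_j,[gf]_{j-1}\rangle=i\rd_t\langle w,[gf]_{j-1}\rangle+\langle w,[gf]_j\rangle$. So there is a modified energy $\mathcal E=\omega_0^{2j}+\|f\|^2+O(\int\calQ_{2j})$ with
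\begin{equation}\label{eq:E}
\mathcal E\sim\omega^{2j},\qquad|\rd_t(\mathcal E-\omega_0^{2j})|\aleq\int\calQ_{2j+1}\leq\mathsf L\mu^{-1}\nu^{2j}+\mu^{-C\varsigma}\omega^{2j}.
\end{equation}

\step2 Virial identity.

Let $\alpha=A^*w-f=[gw]_{j-2}$ and $\mathcal V=\Im\langle r\phi(f-\alpha),w\rangle$. For the moment, freeze $R_0$. Since $(r\phi)'=\phi^2$, we have
\[
A(r\phi w)=-r\phi(f+\alpha)+\zeta w,\qquad\zeta\coloneqq\phi^2-(3+2A_\theta)\phi.
\]
From \eqref{eq:leib} and \eqref{eq:hier} we obtain
\[
\rd_t\mathcal V=\Re\langle w_j,2r\phi f-\zeta w\rangle+\Re\langle[gw]_{j-1},r\phi w\rangle.
\]
The two terms containing $\langle w_j,r\phi\alpha\rangle$ have cancelled. Substitute $w_j=Af+[gf]_{j-1}$ and integrate by parts:
\[
\Re\langle Af,2r\phi f-\zeta w\rangle=-2\|\phi f\|^2-\Re\langle f,\zeta\alpha\rangle+\Re\langle f,\zeta'w\rangle.
\]
Here $\zeta'=r\phi|u|^2+O(\phi^2/R_0)$. The first part has a good sign, since
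\[
\Re\langle A^*w,r\phi|u|^2w\rangle=\int\Big(\frac{\phi^2-3\phi}2|u|^2+r\phi\Re g\Big)|w|^2\leq\int r\phi|g||w|^2.
\]
Consequently,
\begin{align*}
\rd_t\mathcal V+2\|\phi f\|^2\leq C\Big\{&R_0^{-1}\|\phi f\|\|\phi w\|+\int\calQ_{2j}+\int r\phi|u|^2|\alpha||w|\\
&+\sum_{a+b=j-1}\int r\phi|g_a|\big(|f_b||f|+|w_b||w|\big)\Big\}.
\end{align*}

We split the integrals at $R_0$ and apply Lemma~\ref{lem:fixed}. In the third term we use $\|r\phi|u|^2\|\leq\mathsf L$ and put $w$ in $L^\infty$. In the sum we put $f_b$ and $w_b$ in $L^\infty$, using $r\phi\leq\min(r,R_0)$ and $r\phi H\aleq1$. The first term and the region $r\leq R_0$ contribute at most $\mathsf L(\mu\nu)^{-1/2}\nu^{2j}$. The region $r\geq R_0$ contributes at most $\mathsf LR_0\omega^{2j-1/2}\leq\mathsf L\mu\omega^{2j-\eps_1/4}$. Both are $o(\nu^{2j})$.

We also have $|\mathcal V|\aleq R_0\omega^{2j-1/2}\leq\mu\omega^{2j-\eps_1/4}$. Restoring the time dependence of $R_0$ and using \eqref{eq:top}, we arrive at
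\begin{equation}\label{eq:V}
\rd_t\mathcal V\leq-c\nu^{2j}+C\big(\omega_0^{2j}+\mu\omega^{2j-\eps_1/8}+|\mu'|\omega^{2j-\eps_1/4}\big).
\end{equation}

\step3 Conclusion.

Set $\mathcal F=\mathcal E^{1-\eps_1/(16j)}+\mu^{-1}\mathcal V$, so that $\mathcal F\sim\omega^{2j-\eps_1/8}$. In $\rd_t\mathcal F$, the term $\mathsf L\mu^{-1}\nu^{2j}$ of \eqref{eq:E} carries the factor $\omega^{-\eps_1/8}$. It is therefore absorbed by the negative term in \eqref{eq:V}, and
\[
\rd_t\mathcal F\leq C\big(\mu^{-C\varsigma}+|\mu'|\mu^{-1+\eps_1/8}\big)\mathcal F+C(1+|\mu'|)\mu^{-1}\omega_0^{2j}.
\]
The coefficient of $\mathcal F$ is integrable, because $\mu$ is monotone and $\mu\geq\tau^K$. Hence $\mathcal F\aleq\mathcal F(t_0)+\mu^{-1}\omega_0^{2j}$. Since $j\geq2/\eps_1$, the proposition follows.
\end{proof}

\subsection{The complex scale}

From now on we also assume
\begin{equation}\tag{H2}\label{H2}
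\omega(t_0)\leq\mu(t_0)^{-1-3\eps_1},
\end{equation}
so that $\omega\aleq\mu^{-1-3\eps_1}$. Lemma~\ref{lem:dec} and Step 1 of Lemma~\ref{lem:fixed} give
\begin{equation}\label{eq:u0}
u(t,0)=\sqrt8e^{i\tilde\gamma}/\tl+O(|\log\mu|).
\end{equation}
We may therefore define a smooth function $\bl=\lmb e^{i\gamma}$ by
\begin{equation}\label{eq:bl}
\frac{\sqrt8}{\bl(t)}=u(t,0)\exp\Big(i\int_{t_0}^tW(s,0)\,ds\Big).
\end{equation}
Then $\lmb=(1+o(1))\tl\geq\tau^{2K}$ and $|h_a(t,0)|=\sqrt8|\rd_t^a\bl^{-1}|$. Put $\varpi\coloneqq\lmb^{-1-\eps}$. Lemma~\ref{lem:fixed} yields, for $a\leq M+2$,
\begin{equation}\label{eq:crude}
|\bl^{(a)}|\aleq\lmb(\lmb^{\eps/2}\varpi)^a,\quad\|w_J\|\aleq(\lmb^{\eps/2}\varpi)^{J+\frac12},\quad\int_0^1|w_M|\frac{dr}r\aleq(\lmb^{\eps/2}\varpi)^{M+1}.
\end{equation}
In the last bound we also used $|w_M|\leq r^{1/2}\omega^C$ for $r\leq\lmb$, which follows from \eqref{eq:ode} and \eqref{eq:poly}.

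\section{The modulation law}\label{sec:law}

Define $\vartheta(t)$ by $e^{i\vartheta}u(t,0)=\sqrt8/\bar{\bl}$. \textbf{In this section we replace $u$ by $e^{i\vartheta}u$ and $W$ by $W-\vartheta'$.} This preserves the identities of Section~\ref{sec:prelim} involving $\calT$. At $r=0$ we have $h_1/h_0=-i\bl'/\bl$ and $h_{a+1}=D^*f_a=-2\rd_rf_a$. Hence
\begin{equation}\label{eq:origin}
u(t,0)=\frac{\sqrt8}{\bar{\bl}},\quad\rd_ru_1(t,0)=\frac{i\sqrt2\bl'}{\lmb^2},\quad W(t,0)=-2\gamma',\quad W(t,\infty)=-\vartheta'.
\end{equation}

\subsection{Statement of the law}

Let $\Lambda=|\log\lmb|$, $\rho=(r^2+\lmb^2)^{1/2}$, and $R=\lmb^{\eps}\varpi^{-1/2}$, so that $R^2=\lmb^{1+3\eps}$. Let $\Omega(t)\geq1$ be the least number such that
\begin{equation}\label{eq:ma}
|\bl^{(a)}|\leq\lmb m_a\quad(a\leq M+1),\qquad m_a\coloneqq\Omega^{\min(a,n)}\varpi^{(a-n)_+}.
\end{equation}
By \eqref{eq:crude}, $\Omega\aleq\lmb^{\eps/2}\varpi$. Set
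\[
q=\bl^{(n)},\qquad\frkm=\lmb\Omega^n,\qquad\Xi=\|w_J\|,\qquad\mathcal G=\rd_t^J\Big(\bl''\log\lmb^2+\frac{\bl'^2}{\bl}\Big).
\]
The function $\mathcal N\coloneqq\mathcal G-q\log\lmb^2$ equals $\bl$ times a polynomial in $\bl^{(a)}/\bl$, $1\leq a<n$, and their conjugates. Each monomial carries $n$ derivatives in total, so $|\mathcal N|\aleq\frkm$.

\begin{prop}[Modulation law]\label{prop:law}
There is an absolute constant $c_0$ such that, for every $t$ and every $\delta\in[\lmb(t)^{1+5\eps},\lmb(t)^{1+4\eps}]$,
\begin{equation}\label{eq:law}
(\log\delta+c_0)q(t)+\int_{t_0}^t\frac{q(s)\,ds}{t-s-i\delta}=\mathcal G(t)+\mathcal I_\delta(t)+O(\calR(t)).
\end{equation}
Here $\mathcal I_\delta(t)=\sqrt2\,i^{-J}[e^{(\delta+i(t-t_0))\Delta}w_J(t_0)](0)$, and
\begin{equation}\label{eq:rem}
\Big\|\sup_{\delta>0}|\mathcal I_\delta|\Big\|_t\aleq\Xi(t_0),\qquad\|\calR\|_t\aleq\|(\lmb^{\eps/2}+\tau^{1/8})\frkm\|_t+\tau_0^{1/2}(1+\Xi(t_0)).
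\end{equation}
Moreover, $|\vartheta'|\aleq\tau^{-1/8}$.
\end{prop}

By \eqref{eq:hier}, the radial function $w_J$ on $\mathbb R^2$ solves
\begin{equation}\label{eq:wJ}
(i\rd_t+\Delta)w_J=F\coloneqq(V+W)w_J+G,\qquad G=A[gw]_{J-1}+[gf]_J.
\end{equation}
We will show that $F$ is essentially a point source. The time is fixed in the next two subsections.

\subsection{The inner region}

\begin{lem}[Inner bounds]\label{lem:inner}
Let $N\geq J$ and $\lmb\leq r_1\leq1$. Let $(m_a)$ be any positive sequence with $m_0=1$, $m_am_b\leq m_{a+b}$, and $r_1^2m_{a+1}\leq\lmb^{2\eps}m_a$. Assume
\[
|\bl^{(a)}|\leq\lmb m_a\quad(a\leq N+1),\qquad\int_0^{r_1}|w_N|\rho^2\frac{dr}r\aleq\lmb m_{N+1}.
\]
Then, for $r\leq r_1$, $a\leq N$, and $b<N$,
\begin{equation}\label{eq:inner}
|h_a|\aleq\frac{\lmb m_a}{\rho^2},\quad|f_a|\aleq\frac{\lmb m_{a+1}r}{\rho^2},\quad|w_b|\aleq\frac{\Lambda\lmb m_{b+2}r^2}{\rho^2},\quad|G|\aleq\frac{\Lambda\lmb^3m_n}{\rho^4}.
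\end{equation}
\end{lem}

\begin{proof}
Let $S_b(r)=\int_0^r|w_b|\rho^2dr'/r'$. We work on the maximal interval $[0,r_2]\subset[0,r_1]$ where $S_b\leq\lmb m_{b+1}$ for all $b<N$. By \eqref{eq:hier} and \eqref{eq:ode},
\begin{gather*}
\frac{f_a}{r\Theta}=-\frac{h_{a+1}(0)}2+\int_0^r\frac{w_a+[gf]_{a-1}}{r'\Theta}dr',\qquad\frac{h_a}\Theta=h_a(0)+\int_0^r\frac{f_a+[gh]_{a-1}}\Theta dr',\\
r^2\Theta w_b=-\int_0^r(f_{b+1}+[gw]_{b-1})\Theta r'^2dr'.
\end{gather*}
We have $|h_a(0)|\aleq m_a/\lmb$ and $\Theta\sim\lmb^2/\rho^2$. The first two bounds in \eqref{eq:inner}, up to the index $a$, imply $|g_a|\aleq\lmb^2m_{a+1}r/\rho^4$ and $\int_0^r|g_a|dr'\aleq m_{a+1}$. So these two bounds follow from the first line, by induction in the order $f_0,h_0,f_1,h_1,\dots$. The second line then gives the bound for $w_b$ by induction on $b$. It implies $S_b\aleq\Lambda\lmb m_{b+2}r_1^2\ll\lmb m_{b+1}$, and hence $r_2=r_1$.

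Finally, the Leibniz rule gives
\begin{equation}\label{eq:G}
\begin{aligned}
|G|\aleq\sum_{a+b=J}|g_a||f_b|+\sum_{a+b+c=J-1}\Big(&|Dh_a||f_b||w_c|+|h_a||Af_b||w_c|\\
&+|h_a||f_b||A^*w_c|+r^{-1}|h_a||f_b||w_c|\Big).
\end{aligned}
\end{equation}
By \eqref{eq:hier}, we have $|Dh_a|\aleq\lmb m_a/\rho^3$, $|Af_b|\aleq\lmb m_{b+1}/\rho^2$, and $|A^*w_c|\aleq\Lambda\lmb m_{c+2}/\rho$. The bound for $G$ follows.
\end{proof}

By \eqref{eq:crude} and the choice of $M$, the lemma applies with $N=M$, $r_1=R$, and the sequence \eqref{eq:ma}. We now extract the leading terms.

\begin{lem}[Inner expansion]\label{lem:exp}
For $r\leq R$ we have $|W|\aleq\Omega\lmb^2/\rho^2$ and $|2+A_\theta|\aleq\lmb^2/\rho^2$. For $\lmb^{3/4}\leq r\leq R$,
\begin{equation}\label{eq:match}
rf_{J+1}=-\sqrt2\,i^Jq+O(\lmb^\eps\frkm),\qquad\sqrt2\,i^{-J}w_J=(\log r^2-1)q-\mathcal G+O(\lmb^\eps\frkm).
\end{equation}
\end{lem}

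\begin{proof}
Write $\varphi=\mathcal O_b(B)$ if $|\rd_t^a\varphi|\aleq Bm_{a+b}$ on $r\leq R$ for $a+b\leq n+10$. Such relations can be multiplied, differentiated in $t$, and integrated in $r$. Also $\mathcal O_{b+1}(B)\subset\mathcal O_b(\varpi B)$, at the cost of one unit in the range of $a+b$. At the end we only need $a+b\leq n$.

We have $g=\mathcal O_1(\lmb^2r/\rho^4)$. Hence $W=-2\gamma'-\int_0^r\Re g\,dr'$ and $\rd_t\log\Theta=\int_0^r\Im g\,dr'$ are $\mathcal O_1(1)$. So the bounds \eqref{eq:inner} also hold for ordinary time derivatives of $u,u_1,u_2$. By \eqref{eq:origin},
\begin{equation}\label{eq:ratios}
\frac u\Theta=\frac{\sqrt8}{\bar{\bl}}+\mathcal O_1\Big(\frac{r^2}\lmb\Big),\qquad\frac{u_1}{r\Theta}=\frac{i\sqrt2\bl'}{\lmb^2}+\mathcal O_2\Big(\frac{\Lambda r^2}\lmb\Big).
\end{equation}
To compute $y=1/\Theta$, observe that
\[
r^3\rd_r\Big(\frac{\rd_ry}r\Big)=y\Big(\frac12r^2|u|^2+A_\theta(2+A_\theta)\Big)=y\int_0^r\Re g\;r'^2dr'.
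\]
The second equality is checked by differentiating the bracket. Thus $\rd_r(\rd_ry/r)=\mathcal O_1(\Lambda r/\rho^2)$. At the origin, $y=1$ and $\rd_ry/r=2/\lmb^2$. Hence
\[
\rd_ry=2r/\lmb^2+\mathcal O_1(\Lambda^2r),\qquad y=\rho^2/\lmb^2+\mathcal O_1(\Lambda^2r^2).
\]
This proves the bound for $2+A_\theta=(2y-r\rd_ry)/y$.

Put $\eta=\Lambda^2\varpi\rho^2$, so that $\eta\aleq\Lambda^2\lmb^{2\eps}$. From \eqref{eq:ratios} we obtain, in turn,
\begin{gather*}
u=\frac{\sqrt8}{\rho^2}\big(\bl+\mathcal O_0(\lmb\eta)\big),\qquad u_1=\frac{i\sqrt2r}{\rho^2}\big(\bl'+\mathcal O_1(\lmb\eta)\big),\\
W=\frac{\lmb^2}{\rho^2}\big(-2\gamma'+\mathcal O_1(\Lambda\eta)\big),\qquad
\calT u_1=-\frac{\sqrt2r}{\rho^2}\Big(\bl''-\frac{2\lmb^2}{\rho^2}\frac{\bl'^2}{\bl}+\mathcal O_2(\lmb\Lambda\eta)\Big).
\end{gather*}
Now integrate $A^*u_2=\calT u_1$ from the origin, using
\[
\int_0^r\frac{r'^3}{\rho^4}dr'=\frac12\log\frac{\rho^2}{\lmb^2}-\frac{r^2}{2\rho^2},\qquad\int_0^r\frac{\lmb^2r'^3}{\rho^6}dr'=\frac{r^4}{4\rho^4}.
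\]
For $\lmb^{3/4}\leq r\leq R$ this gives
\begin{equation}\label{eq:u2}
\sqrt2u_2=\Big(\log\frac{r^2}{\lmb^2}-1\Big)\bl''-\frac{\bl'^2}{\bl}+\mathcal O_2(\lmb^{1+\eps}).
\end{equation}
In this region $W=\mathcal O_1(\lmb^{1/2})$. So $\calT^J$ may be replaced by $(i\rd_t)^J$ when it acts on $\calT u_1$ or $u_2$, and \eqref{eq:match} follows.
\end{proof}

\begin{rem}
The coefficient of $\bl'^2/\bl$ in \eqref{eq:u2} determines $\beta_1$. It can be tested on the explicit solution $S=e^{-ir^2/(4|t|)}Q_{|t|,0}$, $t<0$. There $\bl=|t|$ and $u_2=-r^2S/(4t^2)$. Thus $\sqrt2u_2\approx-1/|t|$ for $|t|\ll r\ll|t|^{1/2}$, in agreement with \eqref{eq:u2}.
\end{rem}

\subsection{The forcing term}

Write $X\lessapprox Y$ for $X\aleq\lmb^{-C\eps}Y$, where $C$ depends only on $n$. Since $\lmb\geq\tau^{2K}$, we can choose $\eps$ so that each such loss is at most $\tau^{-1/8}$.

\begin{lem}[Forcing term]\label{lem:F}
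We have
\begin{gather}
|F|\aleq\Lambda\frkm\frac{\lmb^2}{\rho^4}\quad(r\leq R),\qquad\int_0^RF\,rdr=\sqrt2\,i^Jq+O(\lmb^\eps\frkm),\label{eq:Fin}\\
\|W\|_{L^\infty(r\geq R)}\lessapprox1,\qquad\|F\|_{L^2(r\geq R)}\lessapprox1+\Xi+\frkm.\label{eq:Fout}
\end{gather}
\end{lem}

\begin{proof}
\textbf{Step 1.} The inner region and the potentials.

For $r\leq R$, Lemma~\ref{lem:exp} gives $V+|W|\aleq\lmb^2/(r^2\rho^2)$. The pointwise bound for $F$ then follows from \eqref{eq:inner}. The integral in \eqref{eq:Fin} equals $R\rd_rw_J(R)+\int_0^Ri\rd_tw_J\,rdr$. The second term is $O(\Lambda R^2\varpi\frkm)$. The first is $-Rf_{J+1}(R)+O(\Lambda\frkm\lmb^2/R^2)$, and we apply \eqref{eq:match}.

For $r\geq R$, \eqref{eq:static} gives $|u|+V\lessapprox1$. Also $|W|\leq|W(R)|+\|u/r\|_{L^2(r\geq R)}\|u_1\|\lessapprox1$. It remains to estimate $G$ on $r\geq R$.

\step2 The intermediate region.

Define $P$, $\Omega_1$, and $r_1$ by
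\[
P=1+\Xi+\lmb\Omega^{J+3/2}=\lmb\Omega_1^{J+3/2},\qquad r_1=\lmb^\eps\Omega_1^{-1/2}.
\]
Then $P\leq1+\Xi+\frkm$. By \eqref{eq:crude}, $\Omega\leq\Omega_1\leq\varpi$, so $r_1\geq R$ and $\lmb\Omega_1\lessapprox1$. Moreover,
\[
\int_0^{r_1}|w_J|\rho^2\frac{dr}r\aleq\Lambda R^2\frkm+r_1\Xi\aleq\lmb\Omega_1^{J+1}.
\]
So Lemma~\ref{lem:inner} applies with $N=J$ and $m_a=\Omega_1^a$. In particular,
\[
\|G\|_{L^2(R\leq r\leq r_1)}\aleq\Lambda\lmb^3\Omega_1^nR^{-3}\lessapprox(\lmb\Omega_1)^{1/2}P\lessapprox P.
\]

\step3 The outer region.

Let $\omega_1$ be the least number with $\omega_1\geq P^{2/(2J+1)}$ and $\|\psi_p\|\leq\omega_1^{p/2}$ for $1\leq p\leq2J+1$. Since $\lmb\Omega_1\lessapprox1$,
\begin{equation}\label{eq:weights}
\lmb\Omega_1^{1+p/2}\lessapprox P^{p/(2J+1)}\leq\omega_1^{p/2},\qquad0\leq p\leq2J+1.
\end{equation}
Give $h_a,f_a,w_a$ the weights $2a,2a+1,2a+2$, and let $\mathcal D$ stand for $D,A,A^*$, respectively. We claim that any such function $\varphi$ of weight $p\leq2J+1$ satisfies
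\begin{equation}\label{eq:outer}
\|\mathcal D\varphi\|_{L^2(r\geq r_1)}+\|\varphi\|_{L^\infty(r\geq r_1)}\lessapprox\omega_1^{p/2}.
\end{equation}
By \eqref{eq:hier}, $\mathcal D\varphi$ equals $\psi_p$ plus cubic terms with factors of lower weight. By induction on $p$, putting one factor $f_b$ in $L^2$, the cubic terms have norm $\lessapprox\omega_1^{p/2-1}$. Next, $|\varphi(r_1)|\lessapprox\omega_1^{p/2}$ by Step 2 and \eqref{eq:weights}. We integrate \eqref{eq:ode} from $r_1$, using \eqref{eq:Theta}. For $f_a$ and $w_a$ in $r\geq1$, we use the Sobolev inequality instead. This proves \eqref{eq:outer}.

Inserting \eqref{eq:outer} in \eqref{eq:G} gives $\|G\|_{L^2(r\geq r_1)}\lessapprox\omega_1^{J+1/2}$. So it suffices to show that $\theta_0\coloneqq P^{2/(2J+1)}/\omega_1$ satisfies $\theta_0^{-1}\lessapprox1$. With top index $J$, Step 2 and \eqref{eq:weights}--\eqref{eq:outer} give
\[
\int\calQ_p\lessapprox\lmb^2\Omega_1^{p+2}+\omega_1^{p-1}\lessapprox\theta_0\omega_1^p,\qquad1\leq p\leq2J.
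\]
If $\theta_0\ll\lmb^{C\eps}$, then \eqref{eq:interp} and \eqref{eq:convex} would yield $\Xi\gtrsim\omega_1^{J+1/2}\gg P$. This is impossible.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:law}}

The bound for $\vartheta'$ follows from \eqref{eq:origin} and \eqref{eq:Fout}.

\step1 The outer forcing.

By \eqref{eq:wJ}, Lemma~\ref{lem:F}, and $|w_J|\aleq\Lambda\frkm$ for $r\leq R$,
\[
\rd_t\Xi^2\aleq\tau^{-1/8}(1+\Xi^2+\frkm^2).
\]
So $\Xi(t)\aleq1+\Xi(t_0)+\tau^{-1/16}\|\frkm\|_t$. Insert this in \eqref{eq:Fout}, and use $\|\frkm\|_s\leq\tau(s)^{-1/8}\|\tau^{1/8}\frkm\|_s$. We obtain
\begin{equation}\label{eq:L1L2}
\int_{t_0}^t\|F(s)\|_{L^2(r\geq R)}\,ds\aleq\tau_0^{1/2}(1+\Xi(t_0))+\|\tau^{1/8}\frkm\|_t.
\end{equation}
For radial $\varphi$, the value $[e^{(\delta+it)\Delta}\varphi](0)$ is a constant multiple of $\int_0^\infty e^{-(\delta+it)\xi}\hat\varphi(\sqrt\xi)\,d\xi$. Plancherel's theorem and the Poisson maximal inequality give
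\begin{equation}\label{eq:max}
\Big\|\sup_{\delta>0}\big|[e^{(\delta+it)\Delta}\varphi](0)\big|\Big\|_{L^2_t(\mathbb R)}\aleq\|\varphi\|.
\end{equation}
This proves the bound for $\mathcal I_\delta$.

\step2 Duhamel's formula.

With $z=\delta+i(t-s)$, we have
\[
\sqrt2\,i^{-J}[e^{\delta\Delta}w_J(t)](0)=\mathcal I_\delta(t)-\sqrt2\,i^{1-J}\int_{t_0}^t\frac1{2z}\int_0^\infty e^{-r^2/(4z)}F(s,r)\,rdr\,ds.
\]
The left-hand side is a Gaussian average at the scale $\sqrt\delta$. The regions $r\leq\lmb^{3/4}$ and $r\geq R$ contribute $O(\lmb^\eps\frkm)$ to it, by \eqref{eq:inner} and \eqref{eq:crude}. By \eqref{eq:match}, it therefore equals $(\log\delta+c_0)q-\mathcal G+O(\lmb^\eps\frkm)$.

On the right-hand side, the region $r\geq R(s)$ can be included in $\calR$, by \eqref{eq:L1L2}, \eqref{eq:max}, and Minkowski's inequality. For $r\leq R(s)$ we use $|e^{-r^2/(4z)}-1|\leq r^2/|z|$. By \eqref{eq:crude}, the function $\lmb^{1+5\eps}$ has a small Lipschitz constant, so $|z|\gtrsim t-s+\lmb(s)^{1+5\eps}$. By \eqref{eq:Fin}, this region contributes
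\[
-\int_{t_0}^t\frac{q(s)\,ds}{t-s-i\delta}+O\Big(\int_{t_0}^t\frac{\lmb(s)^{\eps/2}\frkm(s)}{(t-s)^{1-\eps/4}}\,ds\Big).
\]
The error satisfies \eqref{eq:rem} by Young's inequality. \qed

\subsection{Two estimates in the time variable}

Take $\delta(t)=\lmb(t)^{1+4\eps}$ and define
\[
\calL\varphi(t)=\Big(\log\frac{\delta(t)}{\lmb(t)^2}+c_0\Big)\varphi(t)+\int_{t_0}^t\frac{\varphi(s)\,ds}{t-s-i\delta(t)}.
\]
Then \eqref{eq:law} becomes
\begin{equation}\label{eq:Lq}
\calL q=\mathcal N+\mathcal I_\delta+O(\calR).
\end{equation}

\begin{lem}[Inversion of $\calL$]\label{lem:inv}
We have $\|\varphi\|_t\aleq\|\Lambda^{-1}\calL\varphi\|_t$. In particular,
\begin{equation}\label{eq:X}
\|q\|_t\aleq\|\frkm/\Lambda\|_t+\frac{1+\Xi(t_0)}{\Lambda(t_0)}.
\end{equation}
\end{lem}

\begin{proof}
Divide $\calL$ by its diagonal coefficient $(1-4\eps)\Lambda+c_0$, and apply Schur's test to the integral part. The integral of its kernel in $s$ is at most $1+O(\eps)$.

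For $t\geq s$, we have $\Lambda(t)\geq(1-\eps)\Lambda(s)$ by \eqref{H1}. We also have $|t-s-i\delta(t)|\geq\max\{t-s,\delta(s)/2\}$, since $|\delta'|\ll1$. So the integral of the kernel in $t$ is at most
\[
(1+O(\eps))\frac{\log_+(\tau(s)/\delta(s))+C}{\Lambda(s)}\leq1-\frac1{2K}+O(\eps).
\]
For small $\eps$, the product of the two bounds is less than $1-\frac1{4K}$. This proves the first claim. The second follows from \eqref{eq:Lq} and \eqref{eq:rem}.
\end{proof}

The next lemma is a pointwise interpolation inequality of the type in \cite{Kal}.

\begin{lem}[Control of $\frkm$]\label{lem:tame}
Let $I\ni t$ be an interval with $\varpi(t)^{-1}\leq|I|\leq1$, on which $\lmb\aleq\lmb(t)$. Then
\[
\frkm(t)\aleq\lmb(t)|I|^{-n}+\mathcal M(\mathbf 1_Iq)(t).
\]
\end{lem}

\begin{proof}
Write the right-hand side as $\lmb(t)d^{-n}$, so that $d\leq|I|$. Let $I'\subset I$ be an interval of length $d$ containing $t$. On $I'$, the function $\bl$ differs from its Taylor polynomial of degree $n-1$ at $t$ by $O(d^n\mathcal M(\mathbf 1_Iq)(t))=O(\lmb(t))$. Hence $|\bl^{(a)}(t)|\aleq\lmb(t)d^{-a}$ for $a<n$.

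For $n\leq a\leq M+1$, apply the same reasoning to $q$ on an interval of length $\varpi^{-1}$. Bound the Taylor polynomial in $L^1$, and the remainder by \eqref{eq:crude} at order $M+2$. This gives $\varpi^{n-a}|\bl^{(a)}(t)|\aleq\mathcal M(\mathbf 1_Iq)(t)+\lmb^2$. Thus $\Omega\aleq d^{-1}$.
\end{proof}

Finally, define $c_a(t)$ and $\xi_a=c_a\tau^a$, for $0\leq a<n$, through
\[
\sum_{b<n}\frac{\bl^{(b)}(t)}{b!}(s-t)^b=\sum_{a<n}c_a(t)(T-s)^a.
\]
Then $\bl^{(b)}=\sum_ac_a\rd_t^b(\tau^a)$ for $b<n$. Writing a dot for $d/dL=\tau\rd_t$, we have
\begin{equation}\label{eq:xi}
c_a'=\frac{(-1)^a\tau^{n-1-a}}{a!\,(n-1-a)!}\,q,\qquad\dot\xi_a=-a\xi_a+O(\tau^n|q|).
\end{equation}

\section{Quantization of blow-up rates}\label{sec:class}

In this section, we prove Theorem~\ref{thm:class}. We first treat case (b), and then reduce (a) to (b).

\subsection{Setup}

In case (a), let $\mu=\tau^\kappa$; note that $\kappa\geq1$ by Theorem~\ref{thm:res}. In case (b), let $\mu$ be a nonincreasing $C^1$ function comparable to $\|\rd_ru\|^{-1}$. For some $K$, assumption \eqref{H1} then holds on $[t_0,T)$ whenever $t_0$ is close to $T$. By Proposition~\ref{prop:rough}, so does \eqref{H2} once $t_0$ is closer still. By Theorem~\ref{thm:res}, $\lmb\aleq\tau$ and $\Lambda\sim L$.

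Write $X(t)=\|q\|_t$, $Z(t)=\|\frkm\|_t$, and $t^+=t+\tau/2$. We will use the following implication, in which $C_1$ is independent of $t_0$ and $t_0$ is close enough to $T$:
\begin{equation}\label{eq:absorb}
\begin{gathered}
\text{if }Z(t)\leq C_1X(t^+)+\widetilde Y(t),\quad\widetilde Y\geq1,\quad\text{and}\quad\widetilde Y(t^+)\leq C_1\widetilde Y(t),\\
\text{then }Z\aleq\widetilde Y.
\end{gathered}
\end{equation}
Indeed, \eqref{eq:X} gives $Z(t)\leq\varepsilon Z(t^+)+C\widetilde Y(t)$, where $\varepsilon\to0$ as $t_0\to T$. We iterate this inequality and use the polynomial bound on $Z$ from \eqref{eq:crude}. From now on, constants may depend on $u$ and $t_0$, and $o(1)$ refers to $t\to T$.

\subsection{Proof under assumption (b)}

\step1 Smallness of the top derivative.

Let $Y(t)=\|\lmb\tau^{-n}\|_t$. Since $\lmb\sim\mu$, we have $Y\gtrsim\lmb\tau^{1/2-n}\to\infty$ and $Y(t^+)\aleq Y(t)$ near $T$. Lemma~\ref{lem:tame} applies with $I=[t,t^+]$. The maximal inequality and \eqref{eq:absorb} give $Z\aleq Y$. Then \eqref{eq:X} gives $X=o(Y)$.

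The same argument with $n+1$ in place of $n$ gives $\|q'\|_t=o(Y/\tau)$. We also have
\begin{equation}\label{eq:sob}
|q(t)|\aleq\tau^{-1/2}\|q\|_{L^2(t-\tau,t)}+\tau^{1/2}\|q'\|_{L^2(t-\tau,t)}.
\end{equation}
Hence $\tau^n|q|=o(y)$, where $y\coloneqq\tau^{n-1/2}Y$.

\step2 One mode dominates.

This step is an ODE argument in the spirit of \cite{MZ}. Let $x^2=\sum_{a<n}|\xi_a|^2$, so that $\lmb\aleq x$. By the definition of $Y$ and \eqref{eq:xi},
\[
\frac{d}{dL}y^2\leq-(2n-1)y^2+C_2x^2,\qquad\frac d{dL}x^2\geq-(2n-2)x^2-o(xy).
\]
If $y^2>2C_2x^2$ at all late times, then $y\aleq\tau^{n-1}$. This contradicts $y\gtrsim\lmb\gtrsim\tau^K$. On the other hand, $y^2/x^2$ is strictly decreasing at any late time when it equals $2C_2$. Hence $y\aleq x$, and $\dot\xi_a=-a\xi_a+o(x)$.

Let $k$ be the least index with $\limsup|\xi_k|/x>0$, and let $z=|(\xi_a)_{a>k}|/|\xi_k|$. Then $\dot z\leq-z+o(1)(1+z)^2$ wherever $z$ is finite, and $z$ is bounded along a sequence of times tending to $T$. Thus $z\to0$. With $c\coloneqq c_k$, we conclude that
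\[
\bl=(1+o(1))c\tau^k,\qquad\dot c=o(|c|),\qquad1\leq k\leq K.
\]

\step3 Quantitative bounds.

Put $B=\lmb\tau^{-n}$. Now $Y\sim\tau^{1/2}B$, and \eqref{eq:X} gives $X\aleq\tau^{1/2}B/L$. Using $n+1$ and \eqref{eq:sob} again, we get $|q|\aleq B/L$. Integrate the equation for $c_a$ from $T$ if $a<k$, and from $t_0$ if $a>k$. This yields
\[
|\xi_a|\aleq\lmb/L\quad(a\neq k),\qquad|\dot c|\aleq|c|/L.
\]
In particular,
\begin{equation}\label{eq:jets}
\bl^{(b)}=c\,\rd_t^b(\tau^k)+O\Big(\frac{\lmb\tau^{-b}}L\Big)\quad(b<n),\qquad\log\frac\tau{\lmb^2}=(2k-1)L+O(\log L).
\end{equation}

\step4 The power of the logarithm.

By \eqref{eq:jets}, we may compute $\mathcal N$ as if $\bl=c\tau^k$ with $c$ constant, up to an error $O(B/L)$. For this function,
\[
\bl''\log\lmb^2+\frac{\bl'^2}\bl=c\tau^{k-2}\big\{k(k-1)(2k\log\tau+\log|c|^2)+k^2\big\}.
\]
If $k\geq2$, this equals $2kc\,\rd_t^2(\tau^k\log\tau)$ plus a polynomial of degree less than $J$. If $k=1$, it equals $c/\tau=c\,\rd_t^2(\tau\log\tau)$. In both cases,
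\[
\mathcal N=(2k-1)\beta_k\,c\,\rd_t^n(\tau^k\log\tau)+O(B/L).
\]
Set $q_*=\beta_kL^{-1}c\,\rd_t^n(\tau^k\log\tau)$. Since $|q_*|+\tau|q_*'|\aleq B/L$, we have
\[
\calL q_*=q_*\log(\tau/\lmb^2)+O(B/L)=\mathcal N+O(B\log L/L).
\]
By \eqref{eq:rem}, the norms of $\mathcal I_\delta$ and $\calR$ are $O(\tau^{\eps/2}Y)$. So \eqref{eq:Lq} and Lemma~\ref{lem:inv} give
\[
\|q-q_*\|_t\aleq\tau^{1/2}B\,\frac{\log L}{L^2}.
\]
As $\rd_t^n(\tau^k\log\tau)=(-1)^{k+1}k!\,(n-1-k)!\,\tau^{k-n}$, the first equation of \eqref{eq:xi} becomes
\[
\frac{c'}c=-\frac{\beta_k}{\tau L}+O\Big(\frac{|q-q_*|}{\tau B}\Big).
\]
The integral of the error over $[t,t^+]$ is $O(L^{-2}\log L)$, which is summable over dyadic intervals. Hence $cL^{\beta_k}$ has a nonzero limit, and so does $\bl/\lmb_k$.

The original solution satisfies $u(t,0)=\sqrt8e^{-i\vartheta}/\bar{\bl}$, and $\vartheta$ converges by Proposition~\ref{prop:law}. The conclusion of Theorem~\ref{thm:class} now follows from \eqref{eq:u0}, Lemma~\ref{lem:dec}, and Theorem~\ref{thm:res}. \qed

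\subsection{Reduction of (a) to (b)}

Under (a), the function $\lmb$ may oscillate by unbounded factors on $[t,t^+]$, so Lemma~\ref{lem:tame} does not apply directly. We first control $\bl''$ in $L^1$.

Fix $\eta\in(0,1)$ such that $[\kappa-\eta,\kappa+\eta]$ contains no integer other than possibly $\kappa$. Define the envelope
\begin{equation}\label{eq:env}
\mathsf e(t)=\tau^\kappa\sup_{t_0\leq s<T}\frac{\lmb(s)}{\tau(s)^\kappa}e^{-\eta|L(s)-L(t)|}.
\end{equation}
Then $\lmb\leq\mathsf e=\tau^{\kappa+o(1)}$, and $\mathsf e$ varies by a bounded factor on $[t,t^+]$. Put $\widetilde{\calR}=\calR+\sup_\delta|\mathcal I_\delta|$.

\step1 Local $L^1$ bound.

Let $t$ be close to $T$, and let $I=[t-d,t+d]$ with $d\leq\tau/8$. We claim
\begin{equation}\label{eq:L1}
d\int_I|\bl''|\aleq\mathsf e(t)+d^{n-1}\int_{4I}\widetilde{\calR}.
\end{equation}
By the absorption argument of \cite{Simon}, it suffices to prove this with the extra term $o(1)\,d\int_{3I}|\bl''|$ on the right. Indeed, take the supremum of $|I'|\int_{I'}|\bl''|$ over all $I'$ with $4I'\subset4I$, and split each $I'$ into eight equal parts. The extra terms are then $o(1)$ times this supremum.

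By \eqref{eq:crude}, we may assume $d\geq\varpi^{-1}$. Freeze $\mu=\tau(t)^\kappa$ and $\delta=\mu^{1+9\eps/2}$ on $4I$. Set
\begin{gather*}
\mathsf k(s)=\mathbf 1_{s>0}\frac{\chi(2s/d)}{s-i\delta},\qquad\mathcal B=\Big(\log\frac\delta{\mu^2}+c_0\Big)\bl''+\mathsf k*\bl'',\\
\mathcal N_0=\bl''\log\frac{\lmb^2}{\mu^2}+\frac{\bl'^2}\bl.
\end{gather*}
In \eqref{eq:law}, integrate by parts $n$ times in the part of the integral not covered by $\mathsf k$. Since $n>\kappa+1$, this gives
\begin{equation}\label{eq:local}
\rd_t^J(\mathcal B-\mathcal N_0)=O(\mathsf ed^{-n}+\widetilde{\calR})\quad\text{on }2I.
\end{equation}
Thus $\mathcal B-\mathcal N_0$ is a polynomial of degree less than $J$, up to an error $O(\mathsf ed^{-2}+d^{J-1}\int_{2I}\widetilde{\calR})$. We estimate this polynomial by testing against bump functions on $2I$, moving the two derivatives in $\mathcal B$ onto them. The result is
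\[
\int_{2I}|\mathcal B|\aleq\frac{L\mathsf e}d+\int_{2I}|\mathcal N_0|+d^J\int_{2I}\widetilde{\calR}.
\]

Next, let $\lmb_*=\min_{3I}\lmb$ and $\Psi(z)=|z|\log(|z|/\lmb_*)$. On $|z|\geq\lmb_*$, the Hessian of $\Psi$ is at least $1/|z|$. By (a), $\log(\lmb/\lmb_*)=o(L)$ on $3I$. Hence $|\bl'|^2/\lmb\leq\rd_t^2\Psi(\bl)+o(L)|\bl''|$. Integrating against a cutoff gives
\begin{equation}\label{eq:N0}
\int_{2I}|\mathcal N_0|\leq o(L)\Big(\frac{\mathsf e}d+\int_{3I}|\bl''|\Big).
\end{equation}

Finally, $\|\mathsf k\|_{L^1}\leq\log(\tau/\delta)+C$. The diagonal coefficient of $\mathcal B$ exceeds this by $(1-9\eps\kappa)L-C\geq L/2$. Integrate $|\mathcal B|$ against a Lipschitz cutoff that equals $1$ on $I$ and is supported in $2I$. Since $\int s|\mathsf k(s)|ds\aleq d$, we obtain
\[
\frac L2\int_I|\bl''|\leq\int_{2I}|\mathcal B|+C\int_{3I}|\bl''|.
\]
The last three displays prove the claim.

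\step2 Improvement of the remainder.

Choose $d$ by
\[
\tau^\kappa d^{-n}=8^n\tau^{\kappa-n}+\mathcal M(\mathbf 1_{(t_0,t^+)}\widetilde{\calR})(t).
\]
By \eqref{eq:L1}, $d\sup_I|\bl'|\leq\tau^{\kappa-o(1)}$. Together with \eqref{eq:crude}, this shows that $\lmb\leq2\lmb(t)$ on an interval of length $\max\{\tau^{o(1)}d,\varpi^{-1}\}$ starting at $t$. Lemma~\ref{lem:tame} and the maximal inequality now give
\[
Z(t)\leq C_1X(t^+)+C\tau^{-o(1)}\big(\tau^{-p_0}+\|\widetilde{\calR}\|_{t^+}\big),\qquad p_0\coloneqq n-\kappa-\tfrac12.
\]
If $Z\aleq\tau^{-p}$ for some $p\geq p_0$, then $\|\widetilde{\calR}\|_t\aleq\tau^{-p+\eps/2}$ by \eqref{eq:rem}. By \eqref{eq:absorb}, we may then replace $p$ by $\max\{p-\eps/2,p_0\}+\eps/4$. Starting from \eqref{eq:crude}, we reach $p=p_0+\eps/4$ in finitely many steps. Therefore
\begin{equation}\label{eq:Rsmall}
\tau^{n-1/2}\|\widetilde{\calR}\|_{t^+}\aleq\tau^{\kappa+\eps/4}=o(\mathsf e).
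\end{equation}

\step3 Regular variation.

Now take $d=\tau/8$. By \eqref{eq:L1}, \eqref{eq:N0}, and \eqref{eq:Rsmall}, we have
\[
\tau|\bl'|+\tau\int_I|\bl''|\aleq\mathsf e,\qquad\tau\int_{2I}|\mathcal N_0|=o(L)\mathsf e.
\]
The functions $\sigma\mapsto\bl(T-\sigma\tau)/\mathsf e(t)$ are thus locally uniformly Lipschitz on $(0,\infty)$. They are bounded by $\max\{\sigma^{\kappa-\eta},\sigma^{\kappa+\eta}\}$.

Test \eqref{eq:local} against an $L^1$-normalized bump function $\varphi$ on $2I$. The term $\mathcal B$ contributes $\log(d/\mu^2)\int\bl^{(n)}\varphi+O(\mathsf e\tau^{-n})$, where $\log(d/\mu^2)\geq L/2$. All other terms are $o(L)\mathsf e\tau^{-n}$. So every limit of the rescaled functions, as $t\to T$, is a polynomial. By the choice of $\eta$, it is a multiple of $\sigma^\kappa$.

Let $s=s(t)$ attain the supremum in \eqref{eq:env}. Then $s\to T$ and $\mathsf e(s)=\lmb(s)$. Hence
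\[
\lmb(T-\sigma\tau(s))/\lmb(s)\to\sigma^\kappa\quad\text{locally uniformly in }\sigma>0.
\]
If $L(s)-L(t)$ did not tend to zero, moving $s$ towards $t$ would increase the quantity in \eqref{eq:env}. So the same limit holds with $t$ in place of $s$. As $\kappa\geq1$, it follows that $\lmb$ is comparable to a decreasing function. This is (b), and the proof of Theorem~\ref{thm:class} is complete. \qed

\section{Blow-up construction}\label{sec:exist}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Fix $k\geq1$, and take $K=k+3$ and $n=K+3$. We will choose small constants $\eta$, $\sigma$, and $\tau_0$, in this order. Implicit constants do not depend on them unless indicated.

\step1 The incoming wave.

For $v\in C_c^\infty((1,2))$, viewed as a radial function on $\mathbb R^2$, let
\[
\Phi[v](s)=1+[e^{is\Delta}v](0).
\]
This function is analytic for $s>0$, and $\Phi[v]-1$ vanishes to infinite order at $s=0$. The functional $v\mapsto\rd_s^a[e^{is\Delta}v](0)$ is integration against $e^{iy^2/(4s)}$ times a polynomial of degree $a$ in $y^2$. So these functionals are linearly independent for distinct pairs $(a,s)$ with $s>0$.

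We can therefore choose $v$ with $\Phi[v]=(1-s)^k+O((1-s)^n)$. The function $\Phi[v]$ has finitely many zeros in $[0,1)$. Choose $\tilde v$ such that $\widetilde\Phi=\Phi[\tilde v]-1$ is $O((1-s)^n)$ and is nonzero at these zeros. The values of $-\Phi[v]/\widetilde\Phi$ form a null set in $\mathbb C$. After adding a suitable multiple of $\tilde v$ to $v$, we thus have $|\Phi[v]|\sim(1-s)^k$ on $[0,1]$.

For $a<k$, choose $v^a$ with $\Phi[v^a]-1=(1-s)^a+O((1-s)^n)$. For $\alpha\in\mathbb C^k$ with $|\alpha|\leq2\eta$, set $v_\alpha=v+\sum_{a<k}\alpha_a\sigma^{k-a}v^a$ and $\Phi_\alpha=\Phi[v_\alpha]$. If $\eta$ is small, then
\begin{equation}\label{eq:Phi}
\begin{gathered}
\Phi_\alpha=\sum_{a<k}\alpha_a\sigma^{k-a}(1-s)^a+(1-s)^k+O((1-s)^n),\\
|\Phi_\alpha|\sim(1-s)^k\quad\text{on }[0,1-\sigma].
\end{gathered}
\end{equation}

\step2 Initial data.

Let $\lmb_0=\tau_0^2$, $\Lambda_0=\log(\tau_0/\lmb_0^2)$, $B_0=\lmb_0\tau_0^{-n}$, and $y=r/\sqrt{\tau_0}$. Prescribe
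\[
u(t_0)=\chi(y)Q_{\lmb_0,0}-\frac{\lmb_0\Lambda_0}{\sqrt2\,\tau_0}\Big(v_\alpha''-\frac{v_\alpha'}y\Big)(y).
\]
After rescaling by $\lmb_0$, these data tend to $Q$ in every $H^s$ as $\tau_0\to0$.

At time $t_0$, the function $u_1$ is supported in $1\leq y\leq2$. By \eqref{eq:hier}, so are all $f_a$, $w_a$, and $h_{a+1}$. Hence $\bl(t_0)=\lmb_0$, $\vartheta(t_0)=0$, and all derivatives of $\bl$ vanish at $t_0$. We extend $\bl$ by $\lmb_0$ for $t<t_0$.

On $1\leq y\leq2$, both $2+A_\theta$ and $\tau_0|u|^2$ are $O(\tau_0^2)$, together with their $y$-derivatives. So, up to negligible errors, \eqref{eq:hier} may be evaluated there with $A_\theta=-2$ and without the cubic terms. This gives $\|\psi_p(t_0)\|\ll\tau_0^{-p/2}$, which implies \eqref{H2} when $\mu(t_0)=\lmb_0$. Since
\[
(\rd_y+\tfrac1y)(\rd_y+\tfrac2y)(\rd_y-\tfrac1y)\rd_y=\Delta^2,
\]
it also gives $\sqrt2\,i^{-J}w_J(t_0)=B_0\big(\Lambda_0(i\Delta)^nv_\alpha+O(1)\big)(y)$, with an error bounded in every $C^m$. With $s=(t-t_0)/\tau_0$ and $q_*=B_0\Phi_\alpha^{(n)}(s)$, we conclude that
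\begin{equation}\label{eq:data}
\Xi(t_0)\aleq\Lambda_0B_0\tau_0^{1/2},\qquad\mathcal I_\delta=\Lambda_0q_*+O(B_0)\quad\text{for }\delta\aleq\lmb_0.
\end{equation}

\step3 Bootstrap.

Let $t_1=T-\sigma\tau_0$, $z_-=(\xi_a/\xi_k)_{a<k}$, and $z_+=(\xi_a/\xi_k)_{k<a<n}$. We follow the solution as long as
\begin{equation}\label{eq:boot}
\left\{\begin{aligned}
\tfrac12\|Q'\|\leq\lmb\|\rd_ru\|&\leq2\|Q'\|,\\
|\bl/\lmb_0-\Phi_\alpha(s)|&\leq\tfrac12|\Phi_\alpha(s)|&&\text{for }t\leq t_1,\\
|z_\pm|&\leq3\eta&&\text{for }t>t_1.
\end{aligned}\right.
\end{equation}
Then $\lmb\sim\lmb_0(\tau/\tau_0)^k$ for $t\leq t_1$, and
\begin{equation}\label{eq:logder}
\tau\bl'/\bl=-k+O(\eta)\quad\text{for }t>t_1.
\end{equation}
So \eqref{H1} holds with some $\mu\sim\lmb$ such that $\mu(t_0)=\lmb_0$. In particular, the solution cannot blow up before $T$ while \eqref{eq:boot} holds. The first line of \eqref{eq:boot} is improved by \eqref{eq:u0}.

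We have $\varpi^{-1}\leq\tau$; for $t>t_1$ this follows from \eqref{eq:logder} and \eqref{eq:crude}. Thus Lemma~\ref{lem:tame} applies with $I=[t-\tau,t]$ and gives $\|\frkm\|_t\aleq\lmb\tau^{1/2-n}+\|q\|_t$. Combining this with \eqref{eq:X} and \eqref{eq:data}, we obtain
\begin{equation}\label{eq:qex}
\|\frkm\|_t\aleq\lmb\tau^{1/2-n},\qquad\|q\|_t\aleq\Lambda_0^{-1}\lmb\tau^{1/2-n}+B_0\tau_0^{1/2}.
\end{equation}
The same holds with $n+1$ in place of $n$.

\step4 The interval $[t_0,t_1]$.

Here $\calL q_*=\Lambda_0q_*+O_\sigma(B_0)$. By \eqref{eq:Lq}, \eqref{eq:rem}, \eqref{eq:data}, \eqref{eq:qex}, and Lemma~\ref{lem:inv},
\[
\|q-q_*\|_t\aleq_\sigma\Lambda_0^{-1}B_0\tau_0^{1/2}.
\]
Integrating from $t_0$, we find that $\bl/\lmb_0-\Phi_\alpha=O_\sigma(\Lambda_0^{-1})$ in $C^{n-1}$, as a function of $s$. For small $\tau_0$ this improves the second line of \eqref{eq:boot}, so the solution reaches $t_1$. By \eqref{eq:Phi},
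\begin{equation}\label{eq:t1}
|z_-(t_1)-\alpha|+|z_+(t_1)|\leq C\sigma+O_\sigma(\Lambda_0^{-1})\leq\eta/2.
\end{equation}

\step5 Choice of $\alpha$.

For $t\geq t_1$ we have $B_0\tau_0^{1/2}\aleq\sigma\lmb\tau^{1/2-n}$. So \eqref{eq:qex} and \eqref{eq:sob} give $\tau^n|q|\aleq(\sigma+\Lambda_0^{-1})\lmb$. By \eqref{eq:xi},
\[
\frac d{dL}|z_+|\leq-|z_+|+\frac\eta2,\qquad\frac d{dL}|z_-|\geq|z_-|-\frac\eta2.
\]
In particular $|z_+|\leq\eta$, and \eqref{eq:boot} can fail only through $z_-$.

We conclude with a topological argument as in \cite{CMM}. Suppose that, for every $\alpha$, there is a first time $t(\alpha)\in[t_1,T)$ at which $|z_-|\geq\eta$. The level $|z_-|=\eta$ is crossed transversally, so $t(\alpha)$ is continuous. Then $\alpha\mapsto z_-(t(\alpha))$ is a continuous nonvanishing map on the ball $|\alpha|\leq2\eta$. On the boundary, \eqref{eq:t1} shows that $t(\alpha)=t_1$ and that this map is within $\eta/2$ of the identity. This contradicts Brouwer's theorem.

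Hence, for some $\alpha$, \eqref{eq:boot} holds on $[t_0,T)$. By \eqref{eq:logder}, this solution blows up at $T$ and satisfies (b). Theorem~\ref{thm:class} applies, and \eqref{eq:logder} forces the integer in \eqref{eq:main} to be $k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inf}]
A smooth solution solves a linear Schr\"odinger equation whose potential is bounded with all its derivatives, locally in time. So the flow preserves the Schwartz class, and so does the pseudoconformal transform. As in \cite{KKO2,KKO3}, this transform exchanges global nonscattering solutions with solutions that blow up at time $0$. It sends the parameters $(\lmb(t),\gamma(t))$ at time $t$ to $(\lmb(t)/t,\gamma(t))$ at time $-1/t$. The assumption of the corollary becomes (a) with $\kappa=p+1$, and we apply Theorems~\ref{thm:class} and \ref{thm:exist}.
\end{proof}

\end{document}
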